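\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Eigenfunctions on random hyperbolic surfaces]{On the Gaussian value distribution of eigenfunctions on random hyperbolic surfaces}
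\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Berry's random wave conjecture for random hyperbolic surfaces of large genus. The surfaces are the compactifications of uniformly random covers of a fixed cusped surface. Fix a compact subset of $(\frac14,\infty)$ that avoids the discrete spectrum of the base. With probability tending to one, \emph{every} normalized Laplace eigenfunction with eigenvalue in this set, viewed from a random point, is close in law to a Gaussian random wave of some variance $\sigma^2\in[0,1]$. Any fixed number of such eigenfunctions are nearly jointly Gaussian. This is the analogue for surfaces of the theorem of Backhausz and Szegedy on random regular graphs, and, as in their theorem, the variance is not identified. The proof combines an entropy inequality for random permutations with a martingale representation of the boundary values of an eigenfunction.
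\end{abstract}
\maketitle

\section{Introduction}

In 1977, Berry \cite{Ber} predicted that the eigenfunctions of a classically chaotic system look locally like Gaussian superpositions of plane waves. In particular, if $f$ is a normalized eigenfunction of the Laplacian on a hyperbolic surface and $X$ is a uniform random point, then $f(X)$ should be nearly Gaussian. The numerical evidence is strong \cite{HejRac}. Proofs, however, have mostly concerned spaces with large eigenspaces, where one can take random linear combinations or exploit arithmetic, as in Bourgain's work on the torus \cite{Bou}.

E.~Meckes \cite{Mec1,Mec2} approached the question by Stein's method. For orthonormal eigenfunctions $f_1,\ldots,f_k$ of a compact manifold, with eigenvalues $\lambda_j$, and for $W=(f_1(X),\ldots,f_k(X))$, she proved that
\[
d_W(W,Z)\le\frac1{\min_j\lambda_j}\,\E\Big\|\big[\ip{\nabla f_i(X)}{\nabla f_j(X)}-\lambda_i\delta_{ij}\big]_{i,j}\Big\|_{H.S.},
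\]
where $Z$ is a standard Gaussian vector and $d_W$ is the Wasserstein distance. This bound is effective on manifolds of high dimension. It cannot confirm Berry's prediction on a surface, since the squared gradient of a two-dimensional Gaussian wave is a multiple of a $\chi^2_2$ variable and does not concentrate.

Ab\'ert, Bergeron and Le Masson \cite{ABL} formulated the conjecture in terms of local limits. They also considered the regime in which the eigenvalue stays bounded and the manifold grows. The model for that regime is a theorem of Backhausz and Szegedy \cite{BacSze}: with high probability, every almost eigenvector of a random regular graph is locally close to a Gaussian wave of some variance in $[0,1]$. He, Huang and Yau \cite{HHY} later showed that the variance is one for the extreme nontrivial eigenvectors. For large hyperbolic surfaces, quantum ergodicity \cite{LeMSah} and bounds on $L^p$ norms \cite{GLST} are available, but we know of no earlier result that determines the shape of the value distribution of individual eigenfunctions.

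This paper gives such a result. Take a uniformly random cover of degree $n$ of a fixed cusped hyperbolic surface, as in \cite{HidMag}. Fill in its cusps, as in \cite{BroMak}, to obtain a closed hyperbolic surface $\overline M_n$. Let $I\subset(\frac14,\infty)$ be compact and contain no eigenvalue of the base. We show that
\begin{equation}\label{intro}
\sup_{f_1,\ldots,f_k}\ \min_{0\le\Sigma\le I_k}d_W\big(W,\Sigma^{1/2}Z\big)\longrightarrow0\quad\text{in probability},
\end{equation}
where the supremum runs over all orthonormal $k$-tuples of eigenfunctions of $\overline M_n$ with eigenvalues in $I$. The full statement, Theorem \ref{main}, concerns the whole field seen from a random point. It also covers linear combinations of eigenfunctions with nearby eigenvalues. We do not prove that $\Sigma=I_k$; the deficit $I_k-\Sigma$ measures $L^2$ mass carried by sets of vanishing relative area.

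From \cite{BacSze} we take the idea of differentiating an entropy inequality along a heat flow. Their argument depends on the fact that an eigenvector on a tree passes only two numbers across each edge. An eigenfunction on a surface is determined by its restriction to any open set, so there is no finite-dimensional substitute for these two numbers. We pass to boundary values and compress them to about $q$ coordinates per edge of a tiling. The compression can be tuned so that its entropy cost is an arbitrarily high power of $1/q$. The entropy inequality then yields an approximate Markov property on regions of size polynomial in $q$. On such a region, the posterior mean of a value of the eigenfunction is a martingale whose quadratic variation is a sum of many small local terms. That sum is nearly deterministic, which forces normality.

Several ingredients have antecedents elsewhere. The entropy inequality is a block version of the nonnegativity of Bowen's $f$-invariant \cite{Bow}; compare \cite{BGH}. The martingale is that of Eldan's stochastic localization \cite{Eld}, used for normal approximation in \cite{EMZ}. Boundary realizations and recursions along non-backtracking paths appear in the work of Kuhn and Steger \cite{KuhSte}. The main outside input is the strong convergence theorem of Bordenave and Collins \cite{BorCol}.

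Section \ref{abstract} contains six lemmas, followed by an abstract theorem which says that every eigenfunction process arising from typical covers is Gaussian. Section \ref{surfaces} applies it to closed surfaces.

\subsection{Notation and conventions}

Let $\HH$ be the hyperbolic disc, with center $o$ and distance $d$. Its boundary circle $\Sb$ carries normalized length measure, written $db$ or $|\cdot|$. The Poisson kernel is $P_z(b)=(1-|z|^2)/|z-b|^2$. An eigenfunction with eigenvalue $\lambda$ satisfies $\Delta f=-\lambda f$. For $\lambda=\frac14+\nu^2$, the spherical function is given by
\[
\varphi_\lambda(d(y,z))=\int_\Sb P_y^{1/2+i\nu}P_z^{1/2-i\nu}\,db .
\]
Fix $k\ge1$, and let $\Omega=C(\HH;\R^k)$ with the topology of locally uniform convergence. A \emph{Gaussian wave} with eigenvalues $\lambda_1,\ldots,\lambda_k$ is a centered Gaussian element $\Psi$ of $\Omega$ with
\begin{equation}\label{wave}
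\E\,\Psi_j(y)\Psi_l(z)=\sigma_{jl}\,\varphi_{\lambda_j}(d(y,z)),
\end{equation}
where $\Sigma=[\sigma_{jl}]$ satisfies $0\le\Sigma\le I_k$, and $\sigma_{jl}=0$ when $\lambda_j\ne\lambda_l$.

Fix a connected, oriented, non-compact hyperbolic surface $M=\Gamma\backslash\HH$ of finite area. Cutting along geodesics between cusps gives a fundamental domain $F$ which is a closed ideal polygon with $2r$ sides, $r\ge2$. We assume that $o$ is interior to $F$. The side pairings form a set $S$ consisting of $r$ free generators of $\Gamma$ and their inverses. The Cayley tree is dual to the tiling by the polygons $\gamma F$, and $|\gamma|$ denotes word length.

A directed edge $e=(\gamma,s)$ has \emph{type} $s$ and runs from $\gamma$ to $\gamma s$. Its reversal is $\bar e$, and $[e]=\{e,\bar e\}$. Write $e\to f$ if $f\neq\bar e$ starts where $e$ ends. Let $\ell_e$ be the geodesic between $\gamma F$ and $\gamma sF$, and let $A_e\subset\Sb$ be the arc that it cuts off on the side of $\gamma sF$. Up to endpoints, the arcs $A_f$ with $e\to f$ partition $A_e$. Call $e$ \emph{outward} if $|\gamma s|>|\gamma|$.

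A \emph{block} is a finite connected set $B\subset\Gamma$ containing $1$. Let $\partial B$ be the set of directed edges leaving $B$, let $B^\circ$ be the set of directed edges ending in $B$, and let $E(B)=\partial B\cup B^\circ$. The arcs $A_w$, $w\in\partial B$, partition $\Sb$. For each $s$, the set $\partial B$ contains equally many edges of types $s$ and $s^{-1}$.

The regular representation of $\Gamma$ is denoted $\reg$. A representation $\kappa$ is \emph{tempered} if $\|\kappa(c)\|\le\|\reg(c)\|$ for all $c\in\C[\Gamma]$. Shannon entropy, differential entropy and mutual information are written $H$, $h$ and $I(\cdot\,;\cdot)$.

\section{An Abstract Normality Theorem}\label{abstract}

There are $n!^r$ right actions $\rho$ of $\Gamma$ on $[n]=\{1,\ldots,n\}$. Let $\rho_0$ be the permutation representation on functions of mean zero. A \emph{lift} over $\rho$ is a family $(f^i)_{i\in[n]}$ in $\Omega$ with $f^{i\gamma}=f^i\circ\gamma$.

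Call a probability measure $\mu$ on $\Omega$ \emph{typical} if, along some sequence of $n\to\infty$, there are sets $\mathfrak G_n$ of $\ee^{-o(n)}n!^r$ actions, and a lift over each $\rho\in\mathfrak G_n$, such that uniformly over $\mathfrak G_n$:
\begin{enumerate}
\item[(T1)] $\frac1n\sum_i\delta_{f^i}\to\mu$ weakly;
\item[(T2)] each $\gamma\ne1$ has $o(n)$ fixed points;
\item[(T3)] $\|\rho_0(c)\|\le\|\reg(c)\|+o(1)$ for each $c\in\C[\Gamma]$.
\end{enumerate}
Such a measure is $\Gamma$-invariant. Its Koopman representation is $\kappa(\gamma)G(\omega)=G(\omega\circ\gamma)$.

Throughout this section, $\phi=(\phi_1,\ldots,\phi_k)$ is a random field with a typical law $\mu$. We assume that almost surely $\Delta\phi_j=-\lambda_j\phi_j$, where $\lambda_j=\frac14+\nu_j^2$ and $\nu_j>0$, that no $\lambda_j$ is an $L^2$ eigenvalue of $M$, and that
\begin{equation}\label{L2}
\frac1{\mathrm{area}(F)}\int_F\E\ip{c}{\phi(z)}^2\,dz\le|c|^2\qquad(c\in\R^k).
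\end{equation}
No higher moments are assumed. Constants $C$ may depend on $M$, $k$, the $\lambda_j$, and the vector $u$ fixed below.

The first lemma identifies the covariance of $\phi$.

\begin{lemma}\label{cov}
The restriction $\kappa_0$ of $\kappa$ to the mean-zero functions in $L^2(\mu)$ is tempered. The field $\phi$ is centered and has the covariance \eqref{wave} of a Gaussian wave.
\end{lemma}

\begin{proof}
For bounded continuous $G$ of mean zero, apply (T3) to the centered function $i\mapsto G(f^i)$ and pass to the limit using (T1). This gives $\|\kappa(c)G\|_2\le\|\reg(c)\|\|G\|_2$, so $\kappa_0$ is tempered.

An eigenfunction is reproduced by convolution with a smooth, compactly supported radial kernel. By \eqref{L2}, $\phi_j$ is therefore a smooth equivariant map from $\HH$ to $L^2(\mu)$, and all its covariant derivatives are square integrable over $F$. Its mean is an $L^2$ eigenfunction of $M$, hence zero.

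The complexification of $\kappa_0$ is a representation of $C^*_r(\Gamma)$, a subalgebra of $C(\Sb)\rtimes_r\Gamma$. By \cite[2.10.2]{Dix}, it is contained in a representation of the larger algebra. Thus, on a larger Hilbert space, there are an extension of $\kappa_0$, still written $\kappa$, and a representation $\sE$ of $C(\Sb)$ with $\kappa(\gamma)\sE(g)\kappa(\gamma)^{-1}=\sE(g\circ\gamma^{-1})$.

For $b\in\Sb$, let $\sA_b=\nabla_z\log P_z(b)$, and let $\sN_b$ be its rotation by a right angle. In the upper half-plane with $b=\infty$, these fields are $y\partial_y$ and $\pm y\partial_x$. Hence
\[
\Delta=\sN_b^2+\sA_b^2-\sA_b,\qquad[\sA_b,\sN_b]=\sN_b,\qquad\mathrm{div}\,\sN_b=0.
\]
Apply $\sE$ to the coefficients of these vector fields, regarded as functions of $b$. The result is a pair of operators $\sA,\sN$ on smooth equivariant maps, obeying the same identities. In particular $[\sA,\Delta]=2\sN^2$. The covariant derivatives of $\sA_b$ and $\sN_b$ are uniformly bounded and $M$ is complete, so we may integrate by parts over $F$:
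\[
-2\int_F\|\sN\phi_j\|^2=\int_F\ip{\sA\Delta\phi_j-\Delta\sA\phi_j}{\phi_j}=0 .
\]
So $\sN\phi_j=0$, and $(\sA^2-\sA+\lambda_j)\phi_j=0$. Consequently $\phi_j=\phi_j^++\phi_j^-$, where
\[
\phi_j^\pm=\pm\frac{(\sA-\frac12\pm i\nu_j)\phi_j}{2i\nu_j},\qquad \sA\phi_j^\pm=(\tfrac12\pm i\nu_j)\phi_j^\pm,\qquad\sN\phi_j^\pm=0 .
\]
The map $z\mapsto\sE(P_z^{-1/2\mp i\nu_j})\phi_j^\pm(z)$ is annihilated by $\sA$ and $\sN$, so it is constant.

List the $2k$ maps $\phi_j^\pm$ as $\psi_a$, with signed parameters $\nu_a$. We have shown that
\[
\ip{\psi_a(y)}{\psi_{a'}(z)}=\int_\Sb P_y^{1/2+i\nu_a}P_z^{1/2-i\nu_{a'}}\,dm_{aa'},
\]
where $m_{aa'}$ is the measure $g\mapsto\ip{\sE(g)\psi_a(o)}{\psi_{a'}(o)}$. For $y=z$, this expression descends to a function on $M$.

When $a=a'$, that function is nonnegative and harmonic, hence constant because $M$ has finite area. By Cauchy--Schwarz, the functions for $a\neq a'$ are then bounded. If $\nu_a=\nu_{a'}$ they are harmonic, hence constant. Otherwise they are $L^2$ eigenfunctions with a non-real eigenvalue, hence zero. The Poisson transform $m\mapsto\int P_z^{s}\,dm$ is injective for $\mathrm{Re}\,s>0$ \cite[Introduction, \S4]{Hel}. Therefore $m_{aa'}$ is a multiple of $db$, and it vanishes unless $\nu_a=\nu_{a'}$. Summing gives \eqref{wave}, and \eqref{L2} gives $\Sigma\le I_k$.
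\end{proof}

Let $\cH=L^2(\Sb;\C^k)$, regarded as a \emph{real} Hilbert space. The group acts orthogonally on the $j$-th component by
\[
\pi(\gamma)g=|(\gamma^{-1})'|^{1/2+i\nu_j}\,g\circ\gamma^{-1}.
\]
Let $v_{j,z}$ equal $P_z^{1/2+i\nu_j}$ in the $j$-th component and zero in the others, so that $\pi(\gamma)v_{j,z}=v_{j,\gamma z}$. By Lemma \ref{cov}, the rule $Tv_{j,z}=\phi_j(z)$ defines a contraction on the real span of these vectors. Extend it by zero on the orthogonal complement. Then
\[
T:\cH\to L^2(\mu),\qquad\|T\|\le1,\qquad T\pi(\gamma)=\kappa(\gamma)T,
\]
and every $Tg$ is real and centered. From now on, fix a finite real linear combination $u$ of the $v_{j,z}$. The goal is to prove that $Tu$ is Gaussian.

Parametrize each $\ell_e$ by arc length $t$, equivariantly in the directed edge $e$. Let $b_e(t)\in A_e$ be the endpoint of the perpendicular at $t$. The map $g\mapsto|b_e'|^{1/2+i\nu_j}g\circ b_e$, applied to each component, identifies $\cH_e=L^2(A_e;\C^k)$ isometrically and equivariantly with $L^2(\R;\C^k)$. Let $u_e(t)$ be the image of $u\one_{A_e}$. Put $d_e=d(o,\ell_e)$, and let $t_e$ be the parameter of the point of $\ell_e$ closest to $o$.

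\begin{lemma}\label{geom}\mbox{}
\begin{enumerate}
\item If $e=(\gamma,s)$ is outward, then $C^{-1}\le\ee^{d_e}|A_e|\le C$ and $|t_e|\le C+\log(1+|\gamma|)$. Moreover,
\[
|u_e^{(l)}(t)|\le C_l|A_e|^{1/2}\ee^{-|t-t_e|/2}\quad(l\ge0),\qquad\|u_{\bar e}\|_{L^1}\le C(1+d_e)|A_e|^{1/2}.
\]
\item For $R\ge1$, let $B_R$ be the block of all $\gamma$ such that $\gamma F$ meets the open disc of radius $R$ about $o$. Then $|B_R|\le C\ee^{2R}$. For $w=(\gamma,s)\in\partial B_R$, put $h_w=d(o,\gamma o)-R$. Then
\[
R\le d_w\le2R+C,\qquad h_w\ge-C,\qquad|t_w|\le h_w+C,
\]
and for every $h$,
\[
\sum_{w\in\partial B_R:\,h_w\ge h}|A_w|\le C\ee^{-h/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $z$ is at distance $d$ from $\ell_e$, with closest point at parameter $t_0$. A computation in the upper half-plane shows that $P_z^{1/2+i\nu}\one_{A_e}$ corresponds to
\[
\big[2\pi\big(\cosh d\,\cosh(t-t_0)\pm\sinh d\big)\big]^{-1/2-i\nu}.
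\]
The sign is $+$ if $\ell_e$ separates $z$ from $A_e$, and $-$ otherwise. For the finitely many $z$ occurring in $u$, the quantities $d-d_e$ and $t_0-t_e$ are bounded. For outward $e$, the sign $-$ occurs only when $d$ is bounded. These facts give the estimates on $|A_e|$ and $u_e^{(l)}$. The estimate on $u_{\bar e}$ follows by writing $\cosh d\cosh t-\sinh d=\cosh d\,(\cosh t-1)+\ee^{-d}$.

To bound $t_e$, use the upper half-plane in which $\ell_e$ is the imaginary axis, the parameter $0$ is at $i$, and $o$ has modulus $\ee^{|t_e|}$. Only finitely many tilings arise in this way, and each has a cusp at $\infty$. Its vertical sides divide the half-plane into strips of bounded width. Adjacent tiles lie in equal or adjacent strips, and $\Gamma o$ has bounded height. Hence $\ee^{|t_e|}\le C(1+|\gamma|)$.

For the second part, choose disjoint horoballs, not containing $o$, that lift neighborhoods of the cusps. Up to a bounded error, $d(y,\Gamma o)$ is the depth of $y$ in these horoballs, and it equals $d(y,\gamma o)$ when $y\in\gamma F$. Thus $d(o,\gamma o)\le2R+C$ for $\gamma\in B_R$, which bounds $|B_R|$. For $w\in\partial B_R$, the geodesic $\ell_w$ misses the disc, so $d_w\ge R$. The point of $\ell_w$ with parameter $0$ lies within $C$ of $\gamma o$, and its distance $d'$ from $o$ satisfies $\cosh d'=\cosh d_w\cosh t_w$. The bounds on $d_w$, $h_w$ and $t_w$ follow.

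Now let $b\in A_w$, and let $y$ be the point at distance $R$ on the ray from $o$ to $b$. We claim that $d(y,\gamma F)\le C$. The ray leaves $\gamma F$ no earlier than $y$. If $y\notin\gamma F$, it meets $\gamma F$ at a later point $y''$. The convex set $\gamma F$ also contains a point $y'$ with $d(o,y')<R$. Since the triangle $oy'y''$ is thin, $y$ is within $C$ of $[y',y'']$, proving the claim. It follows that $h_w\le d(y,\Gamma o)+C$.

It remains to bound the proportion of the circle of radius $R$ lying at depth at least $h$ in the horoballs. Consider a horoball at distance $d$ from $o$. The point of the circle at angle $\alpha$ from the base of the horoball has depth at least $h$ exactly when
\[
2\sinh R\,\sin^2(\alpha/2)\le\ee^{-d-h}-\ee^{-R}.
\]
For $h\ge0$, the right side is at most $\ee^{-h}(\ee^{-d}-\ee^{-R})$. So this arc is at most $C\ee^{-h/2}$ times as long as the arc of the circle inside the horoball. Sum over the disjoint horoballs.
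\end{proof}

The next two estimates are standard in spirit; for the second, compare \cite{Str}.

\begin{lemma}\label{harm}
Let $\varrho\ge0$.
\begin{enumerate}
\item If $|c|\le1$ and $c$ is supported on $\{\gamma:d(o,\gamma o)\le\varrho\}$, then $\|\reg(c)\|\le C(1+\varrho)\ee^{\varrho/2}$.
\item For all $g\in\cH$,
\[
\sum_{\varrho\le d(o,\gamma o)<\varrho+1}\ip{u}{\pi(\gamma)g}^2\le C\|g\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $c\ge0$. Spread a nonnegative function on $\Gamma$ over small disjoint discs about the points $\gamma o$. This bounds $\|\reg(c)\|$ by $C$ times the norm on $L^2(\HH)$ of the kernel $\one\{d(y,z)\le\varrho+1\}$. That norm is the integral of $\varphi_{1/4}$ over a disc of radius $\varrho+1$, which is at most $C(1+\varrho)\ee^{\varrho/2}$.

For (2), it suffices to take $u=v_{j,z}$. The inner product is then the value at $\gamma^{-1}z$ of the eigenfunction $G(y)=\ip{v_{j,y}}{g}$. By the mean value inequality, it is enough to bound $\int G^2$ over an annulus about $o$ of bounded width. Such an annulus is covered by two horocyclic strips of bounded width, based at antipodal points.

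In the upper half-plane, $G(\cdot+iy)$ is the real part of a convolution of an isometric image of $g$. The Fourier multiplier has modulus $Cy^{1/2}|K_{i\nu_j}(y|\omega|)|$. The Bessel function $K_{i\nu_j}$ is bounded on $(0,\infty)$ because $\nu_j\neq0$. Hence $\int G(x+iy)^2\,dx\le Cy\|g\|^2$. Integrating against $dy/y^2$ over the strip completes the proof.
\end{proof}

We now compress the boundary values and construct a Gaussian field with which to compare them. Let $q\ge1$ and $0<\eta<\frac12$; the constants $C$ will not depend on these parameters. Let $U_e\subset\cH_e$ be spanned by the first $q$ Hermite functions of $t$ in each complex component. Its real dimension is $p=2kq$. Let $\Pi_e$ be the orthogonal projection onto $U_e$, and define $a_e\in U_e$ and the random vector $x_e\in U_e$ by
\[
a_e=\Pi_eu,\qquad\ip{x_e}{v}=Tv\quad(v\in U_e).
\]
For a family $y=(y_e)$ with $y_e\in U_e$, set
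\[
(\sK y)_e=\sqrt{1-\eta}\sum_{e\to f}\Pi_ey_f .
\]
On $U_e$, define the nonnegative operators
\[
\sD_e=I-\sum_{e\to f}\Pi_e\Pi_f\Pi_e,\qquad\sQ_e=\eta I+\eta^{-1}\sD_e .
\]
The operator $\sD_e$ measures what is lost in one step of the compression. The choice of $\sQ_e$ hides this loss under strong noise.

Let $\zeta_e^\tau$ be independent Brownian motions in $U_e$ with covariance $\tau\sQ_e$, independent of $\phi$. Put
\[
N^\tau=\sum_{m\ge0}\sK^m\zeta^\tau,\qquad Y^\tau=\tau x+N^\tau,\qquad\sC_e=\mathrm{Cov}(N_e^1).
\]
The series converges in $L^2$, since its terms are independent with geometrically decaying variances. The noise is a Bernoulli shift, so the Koopman representation of the pair (field, noise) is again tempered on mean-zero functions. It will also be written $\kappa$. Finally, define
\begin{align*}
\sW_By&=\Big(\big(\sC_w^{-1/2}y_w\big)_{w\in\partial B},\ \big(\sQ_e^{-1/2}(y-\sK y)_e\big)_{e\in B^\circ}\Big),\\
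\sW_{[e]}y&=\big(\sC_e^{-1/2}y_e,\ \sC_{\bar e}^{-1/2}y_{\bar e}\big).
\end{align*}

\begin{lemma}\label{model}\mbox{}
\begin{enumerate}
\item We have $\sC_e\ge I$. The maps $\sW_B$ and $\sW_{[e]}$ are invertible linear functions of $y_{E(B)}$ and $y_{[e]}$, and they send $N^\tau$ to standard Brownian motions.
\item We have $\E|\sQ_e^{-1/2}(x-\sK x)_e|^2\le p\eta$ and $|\sQ_e^{-1/2}(a-\sK a)_e|^2\le\eta\|u\|^2$.
\item For every block $B$ and every integer $\alpha\ge1$,
\[
\sum_{w\in\partial B}\Big(\|u\one_{A_w}-a_w\|^2+\|a_w-\sC_w^{-1}a_w\|^2\Big)\le C_\alpha q^{-\alpha}\eta^{-5}|B|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $N_e^\tau$ depends only on the noise on $e$ and on the edges ahead of it. Thus $\sC_e=\sQ_e+(1-\eta)\sum_{e\to f}\Pi_e\sC_f\Pi_e$, or equivalently
\begin{equation}\label{Crec}
\sC_e-I=(\eta^{-1}-1+\eta)\sD_e+(1-\eta)\sum_{e\to f}\Pi_e(\sC_f-I)\Pi_e .
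\end{equation}
Iterating shows that $\sC_e\ge I$. The components of $\sW_BN^\tau$ depend on disjoint sets of noise variables, as do those of $\sW_{[e]}N^\tau$. The map $\sW_B$ is triangular with invertible diagonal blocks. This proves (1).

For $v\in U_e$, put $v'=v-\sqrt{1-\eta}\sum_{e\to f}\Pi_fv$. Then $\ip{(x-\sK x)_e}{v}=Tv'$ and $\ip{(a-\sK a)_e}{v}=\ip{u}{v'}$. By orthogonality,
\[
\|v'\|^2\le\ip{\sD_ev}{v}+\eta^2\|v\|^2=\eta\ip{\sQ_ev}{v},
\]
and (2) follows.

The Hermite function $\mathfrak h_l$ is an eigenfunction of $t^2-\partial_t^2$ with eigenvalue $2l+1$. By Lemma \ref{geom}, for outward $f=(\gamma,s)$,
\begin{equation}\label{coef}
\Big|\int u_f\,\mathfrak h_l\,dt\Big|\le C_\alpha(1+l)^{-\alpha}(1+|t_f|)^{2\alpha}|A_f|^{1/2}.
\end{equation}
Since $t_f$ is at most logarithmic in $|\gamma|$, this gives
\begin{equation}\label{tail}
\|u\one_{A_f}-\Pi_fu\|^2\le C_\alpha q^{-\alpha}(1+|\gamma|)|A_f|.
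\end{equation}
This bounds the first term in (3).

For the second term, fix $w\in\partial B$ and write $u^w=u\one_{A_w}$. Let $\Pi^{(m)}$ be the sum of the $\Pi_f$ over edges $f$ reached from $w$ in $m$ steps, and put $v_m=\Pi^{(m)}\cdots\Pi^{(0)}u^w$. Iterating \eqref{Crec},
\[
\ip{(\sC_w-I)a_w}{a_w}\le\eta^{-1}\sum_{m\ge0}(1-\eta)^m\|v_m-v_{m+1}\|^2 .
\]
By telescoping and \eqref{tail},
\[
\|v_m-v_{m+1}\|^2\le\Big(\sum_{j=0}^{m+1}\|u^w-\Pi^{(j)}u^w\|\Big)^2\le C_\alpha q^{-\alpha}(m+2)^3|B||A_w|.
\]
Sum over $m$ and $w$, and use $(I-\sC_w^{-1})^2\le\sC_w-I$.
\end{proof}

The size of the sets $\mathfrak G_n$ enters only through the next lemma. Define
\[
\Theta_B(\tau)=I\big(x;Y^\tau_{E(B)}\big)-\frac12\sum_{w\in\partial B}I\big(x;Y^\tau_{[w]}\big).
\]

\begin{lemma}\label{entropy}
Let $B$ be a block and let $0<\theta\le1/(4|B|^2)$. There is $\theta'\in[\theta/2,\theta]$ such that, for all $\tau>0$,
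\[
\theta'\,\Theta_B(\tau)+(1-\theta'|B|)\,\Theta_{\{1\}}(\tau)\ge-C_0(\theta|B|)^{3/2},
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
For a stationary field $Y$, put $\Lambda_B(Y)=h(Y_{E(B)})-\frac12\sum_{w\in\partial B}h(Y_{[w]})$. Let $\mathfrak s=\sum_{s\in S}h(\zeta^\tau_{(1,s)})$. By triangularity,
\[
h(N^\tau_{E(B)})=\sum_{w\in\partial B}h(N^\tau_w)+|B|\mathfrak s .
\]
The types in $\partial B$ are balanced, so $\Lambda_B(N^\tau)=|B|\mathfrak s$. Therefore $\Theta_B=\Lambda_B(Y^\tau)-|B|\mathfrak s$, and we must prove that $Y=Y^\tau$ satisfies
\begin{equation}\label{goal}
\theta'\Lambda_B(Y)+(1-\theta'|B|)\Lambda_{\{1\}}(Y)\ge\mathfrak s-C_0(\theta|B|)^{3/2}.
\end{equation}

It suffices to prove \eqref{goal} for fields of the form
\[
Y=\tau x'+\sum_{m<J}\sK^m\zeta^\tau+\epsilon\zeta'.
\]
Here $x'$ is an equivariant family of bounded continuous functions on $\Omega$, the $\zeta_e'$ are new independent standard Gaussian vectors, $J\ge1$, and $\epsilon>0$. Indeed, such fields approximate $Y^\tau$ in $L^2$. Along the approximation, the marginal densities are uniformly bounded, converge pointwise, and have bounded second moments. Their entropies therefore converge.

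Choose $\rho$ uniformly from $\mathfrak G_n$. Define $Y(i,s)$ on $[n]\times S$ by the same formula, using $x'_{(1,s)}(f^i)$, fresh noise, and the matrices defining $\sK$. Given $\rho$, this is a Gaussian vector with covariance $\mathsf G\mathsf G^*+\epsilon^2$, where $\mathsf G=\sqrt\tau\sum_{m<J}\sK^m\sQ^{1/2}$. By (T2), the spectral measure of $\mathsf G\mathsf G^*$ converges to that of the corresponding operator on the tree. Hence
\[
\liminf\frac1n\log\det(\mathsf G\mathsf G^*+\epsilon^2)\ge2\log\det\nolimits_\Gamma\mathsf G,
\]
where $\det_\Gamma$ is the Fuglede--Kadison determinant \cite{FugKad}, formed with the trace per vertex.

On the tree, each entry of $\sK^m$ is an element of $\R[\Gamma]$ supported on words of length $m$, with $\ell^2$ norm at most $(1-\eta)^{m/2}$. Haagerup's inequality \cite{Haa} states that $\|\reg(c)\|\le(m+1)\|c\|_2$ for such elements. So $\sK$ has spectral radius less than one. Its positive powers have trace zero, because a tree has no closed non-backtracking paths. Expanding the logarithm gives $\det_\Gamma(I-\sK)=\det_\Gamma(I-\sK^J)=1$. By multiplicativity, $\det_\Gamma\mathsf G=\det_\Gamma(\tau\sQ)^{1/2}$, and so $h(Y\mid\rho)\ge n\mathfrak s-o(n)$.

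Let $\chi(i,s)\in\mathbb Z^p$ record the cube of side $\delta$ containing $Y(i,s)$. Then
\begin{equation}\label{lower}
H(\rho,\chi)\ge r\log n!+n\mathfrak s+2rpn\log(1/\delta)-o(n).
\end{equation}
Write $H_B$ and $H_{[e]}$ for the entropies of the similarly discretized tree field on $E(B)$ and on $[e]$.

To bound $H(\rho,\chi)$ from above, we use a sparse random packing of copies of $B$. Let $\cR$ contain each $i\in[n]$ with probability $\theta$, independently of everything else. Let $\cP$ consist of those $i\in\cR$ for which $\gamma\mapsto i\gamma$ is injective on $B$ and $iB$ is disjoint from $jB$ for every other $j\in\cR$. Condition on $(\rho,\chi)$. By (T2), all but $o(n)$ vertices belong to $\cP$ with probability
\[
\theta'=\theta(1-\theta)^{|BB^{-1}|-1},
\]
and are covered by the packing with probability $\theta'|B|$. Note that $0\le\theta-\theta'\le\theta^2|B|^2$.

Let $H_2$ be the binary entropy function. We have $H(\cP)\le nH_2(\theta)$ and $H(\cP\mid\rho,\chi)\ge H(\cR)-H(\cR\setminus\cP)$. It follows that
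\begin{equation}\label{pack}
I(\cP;\rho,\chi)\le nH_2(\theta^2|B|^2)+o(n).
\end{equation}
Given $\cP$, the pair $(\rho,\chi)$ is determined by the following three pieces of data.

\smallskip
(a) The maps $\gamma\mapsto i\gamma$ on $B$, for $i\in\cP$. For a generator $s$, let $b_s$ be the number of $s$-edges internal to $B$, and put $k_s=b_s|\cP|$. These maps have entropy at most $\sum_s\E k_s\log n$, where the sum is over the $r$ generators.

\smallskip
(b) The labels on $E(B)$ seen from each $i\in\cP$, and the labels on $E(\{1\})$ seen from each uncovered vertex. By subadditivity and concavity, their entropy is at most
\[
n\big[\theta'H_B+(1-\theta'|B|)H_{\{1\}}\big]+o(n).
\]
Here we use that the averaged laws of these patterns converge to those on the tree, by (T1) and (T2), and have bounded second moments.

\smallskip
(c) The remaining $n-k_s$ edges of each generator $s$. By (b), the pair of labels on such an edge is known at both of its ends. Coarsen the pairs to a finite alphabet, and let $n_{s,j}$ be the number of these edges with value $j$. There are at most $\prod_jn_{s,j}!$ ways to join their ends. The packing and the noise are finite-range functions of independent variables. So $k_s/n\to\theta'b_s$, and the frequencies $n_{s,j}/(n-k_s)$ converge in probability to those on the tree. Applying Stirling's formula and then refining the alphabet, the entropy of this step is at most
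\[
\sum_s\Big[\E\log(n-k_s)!-n(1-\theta'b_s)H_{[(1,s)]}\Big]+o(n).
\]

Now $k_s\log n+\log(n-k_s)!\le\log n!+k_s^2/n$. Also $1-\theta'b_s=\theta'(|B|-b_s)+(1-\theta'|B|)$, and $\partial B$ has $2(|B|-b_s)$ edges of type $s$ or $s^{-1}$. Adding (a), (b), (c) and \eqref{pack}, and comparing with \eqref{lower}, gives
\begin{multline*}
\theta'\Big(H_B-\frac12\sum_{w\in\partial B}H_{[w]}\Big)+(1-\theta'|B|)\Big(H_{\{1\}}-\frac12\sum_{w\in\partial\{1\}}H_{[w]}\Big)\\
\ge\mathfrak s+2rp\log(1/\delta)-H_2(\theta^2|B|^2)-\theta^2|B|^2 .
\end{multline*}
As $\delta\to0$, the first bracket equals $\Lambda_B(Y)+2rp|B|\log(1/\delta)+o(1)$, and similarly for the second. The terms in $\log(1/\delta)$ cancel, and \eqref{goal} follows.
\end{proof}

The last lemma is the approximate Markov property. It says that the labels on a boundary edge predict the signal $x_w$ almost as well as the labels on the whole block. Set
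\[
\cD_B(\tau)=\sum_{w\in\partial B}\E\Big|\sC_w^{-1/2}\Big(\E\big[x_w\mid Y^\tau_{E(B)}\big]-\E\big[x_w\mid Y^\tau_{[w]}\big]\Big)\Big|^2 .
\]

\begin{lemma}\label{markov}
If $\eta^{1/2}\le1/(4|B|^2)$, then
\[
\int_0^\tau\cD_B(\tau')\,d\tau'\le C\big(q\tau|B|\eta^{1/2}+|B|^{3/2}\eta^{1/4}\big).
\]
\end{lemma}

\begin{proof}
We use the identity of Guo, Shamai and Verd\'u \cite{GSV}. If $\Phi$ is square integrable and $\beta$ is an independent standard Brownian motion, then
\[
\frac d{d\tau}I(\Phi;\tau\Phi+\beta_\tau)=\frac12\E\big|\Phi-\E[\Phi\mid\tau\Phi+\beta_\tau]\big|^2 .
\]
Apply it to $\sW_Bx$ and to $\sW_{[w]}x$. Let
\[
\varepsilon_e=\E\big|\sC_e^{-1/2}\big(x_e-\E[x_e\mid Y^\tau_{[e]}]\big)\big|^2,
\]
which depends only on $\tau$ and the type of $e$. The edge terms contribute $-\frac12\sum_w(\varepsilon_w+\varepsilon_{\bar w})$ to $2\Theta_B'$. This equals $-\sum_w\varepsilon_w$, since the types in $\partial B$ are balanced.

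By Pythagoras, the boundary components of $\sW_Bx$ contribute $\sum_w\varepsilon_w-\cD_B$. By Lemma \ref{model}, the components in $B^\circ$ contribute at most $2r|B|p\eta$. Thus, for every block,
\[
2\Theta_B(\tau)+\int_0^\tau\cD_B\le2r|B|p\eta\tau .
\]
In particular $\Theta_{\{1\}}(\tau)\le rp\eta\tau$. Lemma \ref{entropy} with $\theta=\eta^{1/2}$ now gives $-\Theta_B(\tau)\le C(q\tau\eta^{1/2}+|B|^{3/2}\eta^{1/4})$, and the result follows.
\end{proof}

\begin{thm}\label{normal}
Let $\phi$ have a typical law and satisfy \eqref{L2}. Suppose that $\Delta\phi_j=-\lambda_j\phi_j$ almost surely, where each $\lambda_j>\frac14$ is not an $L^2$ eigenvalue of $M$. Then $\phi$ is a Gaussian wave with eigenvalues $\lambda_1,\ldots,\lambda_k$.
\end{thm}

\begin{proof}
By Lemma \ref{cov}, it suffices to show that $Tu$ is Gaussian. Let $q\to\infty$, and take
\[
R=30\log q,\qquad B=B_R,\qquad\eta=q^{-800}.
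\]
Then $|B|\le Cq^{60}$, and Lemma \ref{markov} gives $\int_0^q\cD_B\le Cq^{-110}$. Choose $\tau_0\in[q^{-2},2q^{-2}]$ with $\cD_B(\tau_0)\le Cq^{-108}$.

\medskip
\emph{Step 1: the martingale.} Put
\[
\Phi=\sW_Bx,\qquad\hat u=\sW_Ba,\qquad\xi=\ip{\Phi}{\hat u},\qquad Z^\tau=\sW_BY^\tau=\tau\Phi+\beta_\tau,
\]
where $\beta$ is a standard Brownian motion independent of $\Phi$. Let $O_w$ and $O^\circ$ be the coordinate projections onto the component $w\in\partial B$ and onto the components in $B^\circ$. Lemma \ref{model} gives $|\hat u|\le C$ and $\E|O^\circ\Phi|^2\le Cq|B|\eta\to0$. Since
\[
\xi=\sum_{w\in\partial B}T(\sC_w^{-1}a_w)+\ip{O^\circ\Phi}{O^\circ\hat u},
\]
part (3) of that lemma shows that $\xi\to Tu$ in $L^2$.

Let $\sm$ and $\sJ$ be the conditional mean and covariance of $\Phi$ given $Z^\tau=z$. The conditional law is the law of $\Phi$ tilted by $\exp(\ip z\Phi-\tau|\Phi|^2/2)$, so $\nabla\sm=\sJ$. By the usual filtering equation, $\sm$ evaluated along $Z^\tau$ is a martingale with $d\sm=\sJ\,d\tilde\beta$, where $\tilde\beta$ is the innovation Brownian motion. Hence $\xi_\tau=\E[\xi\mid Z^\tau]$ is a continuous martingale. Its quadratic variation over $[\tau_0,q]$ is
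\[
V=\int_{\tau_0}^q|\sJ\hat u|^2\,d\tau .
\]
Comparison with the estimator $\ip{Z^q}{\hat u}/q$ gives $\E(\xi-\xi_q)^2\le|\hat u|^2/q$. Thus $\xi_q\to Tu$ in $L^2$.

\medskip
\emph{Step 2: the quadratic variation is a sum of local terms.} For $w\in\partial B$, write $\sW_{[w]}=\mathsf L_w\sW_B$. Both maps send $N^1$ to a standard Gaussian vector, so $\mathsf L_w\mathsf L_w^*=I$. Let $\sm^w$ and $\sJ^w$ be the conditional mean and covariance of $\sW_{[w]}x$ given $\mathsf L_wZ^\tau$. Use $O_w$ also for the $w$ component of the edge coordinates, and set
\[
g_w(z)=O_w\sm(z)-O_w\sm^w(\mathsf L_wz),\qquad\hat u_w=\sW_{[w]}a=\mathsf L_w\hat u .
\]
Then $\sum_w\E|g_w(Z^\tau)|^2=\cD_B(\tau)$. Writing $\partial$ for the derivative in the direction $\hat u$,
\[
\partial g_w=O_w\sJ\hat u-O_w\sJ^w\hat u_w .
\]

The derivatives $\partial g_w$ and $\partial^2g_w$ consist of conditional central moments of $\Phi$ of orders two and three. Since $\Phi=(Z^\tau-\beta_\tau)/\tau$, these equal, up to sign, the corresponding moments of $\beta_\tau/\tau$. If $\mathfrak p$ is the density of $Z^\tau$, then also $\partial\log\mathfrak p=-\E[\ip{\beta_\tau}{\hat u}\mid Z^\tau]/\tau$. Jensen's inequality gives, with norms taken under the law of $Z^\tau$,
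\[
\|\partial g_w\|_4\le Cq^{1/2}\tau^{-1},\quad\|\partial^2g_w\|_2\le Cq^{1/2}\tau^{-3/2},\quad\|\partial\log\mathfrak p\|_4\le C\tau^{-1/2}.
\]
Integrating by parts,
\[
\E|\partial g_w|^2=-\E\ip{g_w}{\partial^2g_w+\partial g_w\,\partial\log\mathfrak p}\le Cq^{1/2}\tau^{-3/2}\|g_w\|_2 .
\]
By Cauchy--Schwarz,
\[
\int_{\tau_0}^q\sum_w\E|\partial g_w|^2\,d\tau\le Cq^{7/2}\Big(q|B|\int_0^q\cD_B\Big)^{1/2}\le Cq^{-21}.
\]
The interior components are negligible, because It\^o's isometry for the martingale $O^\circ\sm$ gives
\[
\int_{\tau_0}^q\E|O^\circ\sJ\hat u|^2\,d\tau\le|\hat u|^2\,\E|O^\circ\Phi|^2\longrightarrow0 .
\]
Define
\[
G_w=\int_{\tau_0}^q\sJ^wO_w^*O_w\sJ^w\,d\tau,\qquad V'=\sum_{w\in\partial B}\ip{G_w\hat u_w}{\hat u_w}.
\]
The last two estimates show that $\sqrt V-\sqrt{V'}\to0$ in $L^2$. Since $\E V\le\E\xi^2\le C$, we conclude that $\E|V-V'|\to0$.

\medskip
\emph{Step 3: the local terms average out.} In equivariant coordinates, $G_{(\gamma,s)}=\kappa(\gamma)G_{(1,s)}$. Every entry of $\sJ^w$ has $L^4$ norm at most $C/\tau$, as in Step 2. So every entry of $G_w$ has $L^2$ norm at most $Cq/\tau_0\le Cq^3$.

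The Hermite functions are bounded by one. Using $\sC_e\ge I$ and Lemma \ref{geom},
\[
|\hat u_w|^2\le\|a_w\|^2+\|a_{\bar w}\|^2\le Cq\big(\|u_w\|_{L^1}^2+\|u_{\bar w}\|_{L^1}^2\big)\le CqR^2|A_w| .
\]
Expand $V'-\E V'$ according to the type of $w$ and the entry of $G_w$. This gives at most $Cq^2$ terms of the form $\sum_wc_w\kappa(\gamma_w)G$. Here $\gamma_w$ is the starting vertex of $w$, the variable $G$ is centered with $\|G\|_2\le Cq^3$, and $|c_w|\le CqR^2|A_w|$.

For the edges with $h_w\le R/2$, use $|A_w|\le C\ee^{-R}$, temperedness, and Lemma \ref{harm}(1) with $\varrho=3R/2$. For the others, use the triangle inequality and $\sum_{h_w>R/2}|A_w|\le C\ee^{-R/4}$. The result is
\[
\|V'-\E V'\|_2\le Cq^6R^3\ee^{-R/4}=CR^3q^{-3/2}\longrightarrow0 .
\]
Together with Step 2, this gives $\E|V-\E V|\to0$.

\medskip
\emph{Step 4: the martingale starts near zero.} We have $\E\xi_{\tau_0}^2=\E[\xi\,\xi_{\tau_0}]$ and $\xi_{\tau_0}=\ip{\sm}{\hat u}$. In this expression, replace $\xi$ by $Tu$ and discard the interior components. Next, replace $O_w\sm$ by $O_w\sm^w$, at a total cost of at most $C\cD_B(\tau_0)^{1/2}$. Finally, replace $\sC_w^{-1}a_w$ by $a_w$, using Lemma \ref{model}(3). This leaves
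\begin{equation}\label{start}
\E\xi_{\tau_0}^2=\sum_{w\in\partial B}\E\Big[Tu\cdot\E\big[Ta_w\mid Y^{\tau_0}_{[w]}\big]\Big]+o(1).
\end{equation}

Let $(e_{s,l})_{l\ge1}$ be the real orthonormal basis of $\cH_{(1,s)}$ given by the Hermite functions, in order of degree. Regard $T$ as a map into the $L^2$ space of the pair (field, noise), and put
\[
z_{s,l}=T^*\,\E\big[Te_{s,l}\mid Y^{\tau_0}_{[(1,s)]}\big]\in\cH .
\]
Then $\|z_{s,l}\|\le1$. We claim that $\|z_{s,l}\|\to0$ for each fixed $l$. Indeed, for every edge $e$,
\[
I\big(\phi;Y^{\tau_0}_{[e]}\big)\le\frac{\tau_0}2\,\E|\sW_{[e]}x|^2\le p\tau_0\longrightarrow0 .
\]
By Pinsker's inequality, the joint law of $\phi$ and $Y^{\tau_0}_{[e]}$ is within $o(1)$ of the product law in total variation. The conditional expectation of any fixed centered variable in $L^2(\mu)$ therefore tends to zero in $L^2$, as one sees by truncating it. This proves the claim.

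By equivariance, the sum in \eqref{start} equals
\[
\sum_{l\le p}\ \sum_{w=(\gamma,s)\in\partial B}\ip{u}{\pi(\gamma)e_{s,l}}\,\ip{u}{\pi(\gamma)z_{s,l}} .
\]
By \eqref{coef}, the first factor is at most $Cl^{-2}(1+|t_w|)^4|A_w|^{1/2}$ in absolute value. Group the edges by type and by $h=\lfloor h_w\rfloor$. In each group, apply Cauchy--Schwarz, Lemma \ref{geom}(2) and Lemma \ref{harm}(2). The sum is then at most
\[
C\sum_{h\ge-C}(1+|h|)^4\ee^{-h/4}\ \sum_{l\le p}l^{-2}\max_s\|z_{s,l}\| ,
\]
which tends to zero by dominated convergence. Thus $\xi_{\tau_0}\to0$ in $L^2$.

\medskip
By Steps 1 and 4, $\xi_q-\xi_{\tau_0}\to Tu$ in $L^2$, and so $\E V\to\sigma^2:=\E(Tu)^2$. By Step 3, $V\to\sigma^2$ in probability. The Dambis--Dubins--Schwarz theorem represents $\xi_q-\xi_{\tau_0}$ as a standard Brownian motion evaluated at time $V$. It therefore converges in law to $N(0,\sigma^2)$, which must be the law of $Tu$.
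\end{proof}

\section{Eigenfunctions on Random Closed Surfaces}\label{surfaces}

Choose an action $\rho$ of $\Gamma$ on $[n]$ uniformly at random. Let $M_n$ be the quotient of $\HH\times[n]$ by the relation $(\gamma z,i)\sim(z,i\gamma)$. This is a cover of $M$ of degree $n$. Filling in its punctures gives a compact Riemann surface $\overline M_n$. When $M$ is the thrice-punctured sphere, $\overline M_n$ is the Belyi surface of a random pair of permutations.

Bordenave and Collins \cite{BorCol} proved that $\|\rho_0(c)\|\to\|\reg(c)\|$ in probability for every $c\in\C[\Gamma]$. In particular, $M_n$ is connected with probability tending to one. Each $\gamma\ne1$ has $o(n)$ fixed points in probability \cite{Nic}. The cusps of $M_n$ correspond to the cycles of finitely many nontrivial elements of $\Gamma$. Applying the fixed point estimate to the powers of these elements shows that the number $c_n$ of cusps is $o(n)$ in probability.

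A diagonal argument now gives sets $\mathfrak A_n$ of actions, of probability tending to one, on which $M_n$ is connected and on which (T2), (T3) and $c_n=o(n)$ hold uniformly. For these actions and large $n$, the surface $\overline M_n$ has negative Euler characteristic. We equip it with its hyperbolic metric and its normalized area measure.

Fix a unit tangent vector at $o$. For a unit tangent vector $v$ of $\overline M_n$, let $\overline{\mathsf p}_v:\HH\to\overline M_n$ be the oriented isometric covering that sends the fixed vector to $v$. The \emph{local law} of $f:\overline M_n\to\R^k$ is the law in $\Omega$ of $f\circ\overline{\mathsf p}_v$, for uniformly random $v$. Its marginal at $o$ is the law of $W=f(X)$.

\begin{thm}\label{main}
Let $I\subset(\frac14,\infty)$ be compact and contain no $L^2$ eigenvalue of $M$. Let $k\ge1$, $\epsilon>0$, and $\epsilon_n\downarrow0$. With probability tending to one, $\overline M_n$ has the following property.

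Suppose that $\lambda_1,\ldots,\lambda_k\in I$ and that $f_1,\ldots,f_k$ are real orthonormal functions on $\overline M_n$, with $f_j$ a linear combination of eigenfunctions whose eigenvalues lie within $\epsilon_n$ of $\lambda_j$. Then there is a Gaussian wave $\Psi$, with eigenvalues within $\epsilon$ of the $\lambda_j$, such that:
\begin{enumerate}
\item the local law of $f=(f_1,\ldots,f_k)$ is within $\epsilon$ of the law of $\Psi$ in the Prokhorov metric;
\item $d_W(W,\Sigma^{1/2}Z)\le\epsilon$, where $\Sigma\le I_k$ is the covariance of $\Psi(o)$.
\end{enumerate}
In particular, \eqref{intro} holds.
\end{thm}

\begin{proof}
First consider any sequence of actions in $\mathfrak A_n$, together with functions $f$ as in the statement, and suppose that the $\lambda_j$ converge. For each $z$, the point $\overline{\mathsf p}_v(z)$ is uniformly distributed. Hence $\bar f=f\circ\overline{\mathsf p}_v$ satisfies
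\[
\E\ip c{\bar f(z)}^2=|c|^2,\qquad\E|\Delta^m\bar f(z)|^2\le C_m,\qquad\E|(\Delta+\lambda_j)\bar f_j(z)|^2\le\epsilon_n^2 .
\]
By elliptic regularity, the local laws are tight in $C^\infty(\HH;\R^k)$. Every limit is supported on $k$-tuples of exact eigenfunctions.

We next compare the two hyperbolic metrics. The inclusion $\iota:M_n\to\overline M_n$ is holomorphic, so $|d\iota|\le1$ by the Schwarz lemma. By Gauss--Bonnet,
\[
\int_{M_n}(1-|d\iota|^2)=2\pi c_n=o(n).
\]
Thus the normalized area measures are within $o(1)$ of each other in total variation, and $|d\iota|\to1$ in probability. Identify tangent directions of the two surfaces by $\iota$, and let $\mathsf p_v:\HH\to M_n$ be the covering associated with $v$. Then
\[
\iota\circ\mathsf p_v=\overline{\mathsf p}_v\circ\mathfrak f_v,
\]
where $\mathfrak f_v$ is a holomorphic self-map of the disc with $\mathfrak f_v(o)=o$ and $\mathfrak f_v'(o)=|d\iota|$. By Montel's theorem and the equality case of the Schwarz lemma, $\mathfrak f_v$ tends to the identity locally uniformly, in probability. So $f\circ\iota\circ\mathsf p_v$, with $v$ uniform on $M_n$, has the same limit laws as $\bar f$.

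Define a lift over $\rho$ by $f^i(z)=f(\iota(z,i))$. The field $f\circ\iota\circ\mathsf p_v$ has the law of $f^i\circ g$. Here $i$ is uniform in $[n]$, and $g$ is independent, with normalized Haar measure on the orientation-preserving isometries satisfying $go\in F$. The law of $g$ does not depend on $n$, so the laws of $f^i$ are also tight. If they converge to the law of $\phi$, then the local laws converge to the law of $\phi\circ g$. It follows that each $\phi_j$ is almost surely an eigenfunction with the limiting eigenvalue. Fatou's lemma gives \eqref{L2}.

Now suppose that the theorem is false. Then, for infinitely many $n$, a fixed positive proportion of all actions belong to $\mathfrak A_n$ and carry a counterexample. Choose one counterexample for each such action. By the preceding paragraphs, the pairs
\[
\Big(\frac1n\sum_i\delta_{f^i},\ (\lambda_1,\ldots,\lambda_k)\Big)
\]
form a relatively compact set. Cover it by finitely many balls of radius $1/m$. One ball contains the pairs of a positive proportion of the actions for infinitely many $n$. Repeat this within the chosen ball as $m$ increases, and let $m\to\infty$ slowly with $n$. We obtain, along a subsequence, sets $\mathfrak G_n\subset\mathfrak A_n$ of at least $n!^r/n$ actions on which the pairs converge uniformly to a single limit.

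The limiting measure is typical, and the limiting eigenvalues lie in $I$. By Theorem \ref{normal}, it is the law of a Gaussian wave $\Psi$. This law is invariant under isometries, so the local laws of the counterexamples converge to it. Since $\E|W|^2=k$, the laws of $W$ converge to that of $\Psi(o)$ in Wasserstein distance as well. This contradicts the choice of the counterexamples.
\end{proof}

\medskip
\noindent{\bf Remarks:}
\begin{enumerate}
\item For $k=1$, the theorem shows that $f(X)$ is close to $N(0,\sigma^2)$ with $\sigma=\sqrt{\pi/2}\,\|f\|_1$. In particular, with high probability, every eigenfunction with eigenvalue in $I$ satisfies $\|f\|_1\le(\sqrt{2/\pi}+o(1))\|f\|_2$.

\item Suppose that the $f_j^2$ are uniformly integrable, for instance because the $f_j$ are bounded in $L^s$ for some $s>2$. Then second moments pass to the limit and $\Sigma\to I_k$. The eigenfunctions therefore become independent standard Gaussian waves. Concentration of $L^2$ mass on sets of vanishing relative area is thus the only way in which Berry's prediction can fail for these surfaces in the range $I$. We do not exclude such concentration, or even the value $\sigma=0$. The proof uses the eigenvalue equation only approximately, so it applies equally to localized wave packets.

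\item An $L^2$ eigenfunction of $M$ lifts to every cover, which is the reason for excluding the eigenvalues of $M$. The condition $\lambda_j>\frac14$ is used in Lemmas \ref{cov} and \ref{harm}. The argument gives no rate of convergence. It also relies on $\Gamma$ being free, and does not treat Weil--Petersson random surfaces or random covers of a closed surface.
\end{enumerate}

\end{document}
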